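\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title{Asymptotic Equivalence of Gaussian Random Fields and White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A stationary Gaussian time series whose spectral density has H\"older smoothness $\alpha>1/2$ is asymptotically equivalent, in the sense of Le Cam, to a white noise model whose drift is the log spectral density. For random fields, edge effects stand in the way of this reduction. We determine exactly when it holds. A field observed on a growing cube of $\Z^d$, $d\ge2$, is asymptotically equivalent to white noise, and to Whittle's model, if and only if $\alpha>d^2/4$. For $d\ge3$ this exceeds the threshold $d/2$ known from nonparametric regression.

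We also give an edge-corrected white noise model which, for $d=2,3$, is equivalent to the field for every $\alpha>d/2$. The main tool is a finite-sample bound on the Le Cam distance between a Gaussian covariance model and a Gaussian shift model.

\noindent{\bf Keywords:} Asymptotic Equivalence, Edge Effect, Gaussian Random Fields, Le Cam Distance, Spectral Density, Whittle Likelihood
\end{abstract}

\section{Introduction}

\subsection{Context}

Let $\{X_v, v\in\Z^d\}$ be a real, centered, stationary Gaussian field with unknown spectral density $f$. It is observed on the cube $\Lambda=\{1,\dots,N\}^d$, which has $n=N^d$ points. Two simpler models often stand in for these data. Whittle's model treats the discrete Fourier coefficients as independent. The white noise model observes
\begin{equation}\label{wn}
dY(\lambda)=\log f(\lambda)\,d\lambda+\sqrt{2/n}\;dW(\lambda).
\end{equation}
Such a substitution is justified for all decision problems with bounded loss when the Le Cam distance between the models tends to zero. For $d=1$ this was proved by Golubev, Nussbaum and Zhou \cite{GNZ}. To our knowledge the case $d\ge2$ has remained open. We address two questions.

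\noindent{\bf A.} How smooth must $f$ be for the field to be equivalent to these two models?

\noindent{\bf B.} With less smoothness, which Gaussian shift model takes the place of \eqref{wn}?

We answer A in every dimension $d\ge2$: the H\"older exponent must satisfy $\alpha>d^2/4$, and this is enough. We answer B for $\alpha>\max\{d/2,d(d-1)/4\}$, which in dimension three is the whole range $\alpha>d/2$.

The exponent can be understood as follows. The covariances that matter have lags up to $K\approx n^{1/(2\alpha+d)}$. Because of the boundary, each is observed with a relative loss of information of order $K/N$. Such a loss on $K^d$ coordinates is undetectable when $K^{d/2}K/N\to0$, that is, when $\alpha>d^2/4$.

\subsection{Literature Review}

\subsubsection*{Asymptotic Equivalence of Experiments}

Equivalence to white noise was established for regression in \cite{BL} and for density estimation in \cite{Nu}. It fails at smoothness $1/2$ \cite{BZ}. For regression in $d$ variables, Rei{\ss} \cite{Re} proved it for $\alpha>d/2$.

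The closest result to ours is \cite{GNZ}, which covers stationary Gaussian time series with $\alpha>1/2$ by comparing Toeplitz and circulant matrices of slightly different sizes. Butucea, Meister and Rohde \cite{BMR} treat covariance models of moderately growing dimension, through a central limit theorem in total variation. They apply this to sufficiently smooth locally stationary time series.

\subsubsection*{Edge Effects}

Whittle's approximation for fields goes back to \cite{Wh}. Guyon \cite{Gu} showed that for $d\ge2$ the boundary gives the resulting estimators a bias that is not negligible on the scale $n^{-1/2}$. In parametric models it can be removed by rescaling the sample covariances \cite{Gu} or by tapering \cite{DK}, and first-order efficiency is then recovered. Our results say when the boundary is harmless for the whole nonparametric experiment.

\subsubsection*{Equivalence of Gaussian Measures}

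Bachoc, Porcu, Bevilacqua, Furrer and Faouzi \cite{BPBFF}, extending \cite{SY}, give spectral conditions for two Gaussian measures on a bounded domain to be equivalent. The central step is their Lemma~2. Two-sided bounds on the spectral density make an orthonormal system comparable to a system of band-limited functions in $L^2$. Bessel's inequality then bounds its sum of squares at every frequency, and this yields Hilbert--Schmidt control of a covariance perturbation.

We apply the same idea to orthonormal systems of \emph{covariance perturbations} (Lemma~\ref{lem:bessel}). The resulting bound turns out to control the distance between two entire families of Gaussian measures (Theorem~\ref{thm:general}).

Other borrowed ideas are the following. The autoregressive representation in Appendix~A is a discrete form of F\"ollmer's process \cite{Fo}. Replacing a random design by an isometry that favors low frequencies is inspired by \cite{Re}. The two-step localization is that of \cite{Nu}, and we feed it with the classical splitting of centrosymmetric matrices \cite{CB}. The lower bound counts sign errors, in the manner of \cite{BZ}.

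\subsection{Outline}

Section~2 fixes the notation and defines the experiments. Section~3 states the general comparison between covariance models and shift models. Section~4 gives the results for random fields. All proofs are in the Appendix.

\section{Background and Notation}

\subsection{Function Spaces and Matrices}

We fix $d\ge2$. The torus $(\R/2\pi\Z)^d$ carries the uniform probability measure $d\lambda$, with norms $\|\cdot\|_s$ and Fourier coefficients $\hat h(k)=\int h(\lambda)e^{-ik\cdot\lambda}d\lambda$. For $\alpha=r+\beta$, with $r$ an integer and $0<\beta\le1$, let $\|h\|_{C^\alpha}$ be $\|h\|_\infty$ plus the largest $\beta$-H\"older constant of the partial derivatives of order $r$. For fixed $\alpha>0$ and $M>1$ the parameter space is
\[
\cF=\cF(\alpha,M)=\{f \text{ real and even}:\ f\ge1/M,\ \|f\|_{C^\alpha}\le M\}.
\]
We write $\cP_r$ for the real even trigonometric polynomials of degree at most $r$ in each variable.

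For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\HS}$ the Hilbert--Schmidt norm. Let $e_\lambda=(e^{iv\cdot\lambda})_{v\in\Lambda}$, and let $\Lambda^*$ be the set of the $n$ Fourier frequencies $2\pi v/N$, $v\in\Lambda$. For a continuous real even $h$, the Toeplitz and circulant matrices are
\[
T(h)=\int h(\lambda)e_\lambda e_\lambda^*\,d\lambda=[\hat h(v-w)]_{v,w\in\Lambda},
\qquad
T^\circ(h)=\frac1n\sum_{\lambda\in\Lambda^*}h(\lambda)e_\lambda e_\lambda^*.
\]
The Fej\'er operator $\Phi$ multiplies $\hat h(k)$ by
\[
\omega(k)=\prod_{i=1}^d(1-|k_i|/N)_+ .
\]
Note that $n\,\omega(k)$ is the number of pairs of sites of $\Lambda$ at lag $k$.

\subsection{Le Cam Distance and Gaussian Shifts}

We use the total variation distance $\sup_A|P(A)-Q(A)|$. The deficiency of an experiment $\{P_f\}$ with respect to $\{Q_f\}$ is the infimum, over Markov kernels, of the largest distance between the image of $P_f$ and $Q_f$. The Le Cam distance $\Delta$ is the larger of the two deficiencies \cite{LC}. It satisfies the triangle inequality and does not increase when the parameter set is restricted. Bayes risks for a loss with values in $[0,1]$ differ by at most $\Delta$. We write $\equiv$ when $\Delta=0$.

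By Pinsker's inequality, if $A$ and $B$ have their spectra in $[1/c,c]$, then
\begin{equation}\label{tv}
\|\cN(0,A)-\cN(0,B)\|_{\rm TV}\le C_c\min\{\|A-B\|_{\HS},\|A^{-1}-B^{-1}\|_{\HS}\}.
\end{equation}

Let $\vartheta$ map the parameter set into a separable Hilbert space. The shift experiment $\cS[\vartheta]$ observes $\vartheta$ plus standard white noise. Up to $\equiv$, it depends only on the pairwise distances between the values of $\vartheta$. In particular $\cS[\vartheta]\otimes\cS[\vartheta]\equiv\cS[\sqrt2\,\vartheta]$. If $B$ is a linear contraction, $\cS[B\vartheta]$ is a randomization of $\cS[\vartheta]$. Finally,
\begin{equation}\label{shift}
\Delta(\cS[\vartheta],\cS[\vartheta'])\le\sup\|\vartheta-\vartheta'\|.
\end{equation}

\subsection{The Four Experiments}

All four are indexed by $f\in\cF$.

\noindent{\bf 1. The random field:} $\cE_N=\{\cN(0,T(f))\}$.

\noindent{\bf 2. Whittle's model:} $\cW_N=\{\cN(0,T^\circ(f))\}$.

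\noindent{\bf 3. The white noise model} \eqref{wn}: $\cG_N=\cS[\sqrt{n/2}\,\log f]$, in $L^2(d\lambda)$.

\noindent{\bf 4. The edge-corrected model:} $\cG_N^{c}=\cS[\sqrt{n/2}\,\Phi^{1/2}\log f]$.

In the last model, the noise on the $k$th Fourier coefficient of $\log f$ is that of \eqref{wn}, with $n$ replaced by the number of pairs at lag $k$.

\section{General Results}\label{sec:general}

Let $\cA$ be a linear space of real symmetric $q\times q$ matrices, with the Hilbert--Schmidt inner product. Define its \emph{leverage} as $\|\sum_lA_l^2\|$, where $(A_l)$ is an orthonormal basis of $\cA$. The value does not depend on the basis.

\begin{condition}\label{cond}
The spaces $\cA_0\subset\dots\subset\cA_t$ and the numbers $0<\ell_0\le\dots\le\ell_t$ are such that $\cA_j$ has leverage at most $\ell_j$ for every $j$.
\end{condition}

For $H\in\cA_t$, let $H_j$ be its orthogonal projection on the layer $\cA_j\ominus\cA_{j-1}$, where $\cA_{-1}=\{0\}$.

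\begin{theorem}\label{thm:general}
Assume Condition~\ref{cond}, and let $\Theta\subset\{H\in\cA_t:\|H\|\le1/4\}$. With an absolute constant $C$, the experiments indexed by $H\in\Theta$ satisfy
\[
\Delta\bigl(\{\cN(0,I+H)\},\cS[H/\sqrt2]\bigr)\le
C\sup_{H\in\Theta}\Bigl(\sqrt{t+1}+\frac{\|H\|}{\sqrt{\ell_0}}\Bigr)\sum_{j=0}^t\sqrt{\ell_j}\,\|H_j\|_{\HS}.
\]
\end{theorem}

The bound does not require $\|H\|_{\HS}$ to stay bounded, so the measures in the family may be almost mutually singular. Nor does it require the dimension of $\cA_t$ to be small. A large layer is harmless if the signal in it is weak, and this is what gives sharp smoothness thresholds.

\section{Asymptotic Equivalence for Random Fields}\label{sec:fields}

All limits are taken as $N\to\infty$. The first two results answer question A.

\begin{theorem}\label{thm:upper}
If $\alpha>d^2/4$, then $\Delta(\cE_N,\cG_N)\to0$ and $\Delta(\cE_N,\cW_N)\to0$.
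\end{theorem}

\begin{theorem}\label{thm:lower}
If $\alpha\le d^2/4$, then $\liminf\Delta(\cE_N,\cG_N)>0$ and $\liminf\Delta(\cE_N,\cW_N)>0$. If $d\ge3$ and $\alpha<d^2/4$, both distances tend to one.
\end{theorem}

Together with \cite{GNZ}, this places the threshold at $\max\{d/2,d^2/4\}$ in every dimension. In the plane, any smoothness beyond Lipschitz is enough, in spite of the bias found in \cite{Gu}. In space, the threshold is $9/4$, so a bound on the second derivatives of $f$ does not suffice.

The third result shows that the boundary is what raises the threshold, and addresses question B.

\begin{theorem}\label{thm:corrected}
Let $\alpha>d/2$. Then $\Delta(\cW_N,\cG_N)\to0$. If also $\alpha>d(d-1)/4$, which is automatic for $d=2,3$, then $\Delta(\cE_N,\cG_N^c)\to0$.
\end{theorem}

We do not claim that $d(d-1)/4$ is optimal for $\cG_N^c$ when $d\ge4$. For $d/2<\alpha\le d(d-1)/4$ we obtain only a local Gaussian approximation (Lemma~\ref{lem:local}).

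\appendix

\section{Proofs for Section~\ref{sec:general}}

Bordering all matrices with zeros only adds independent standard normal coordinates to the data. We may therefore assume that $q\ge\dim\cA_t$.

\begin{proof}[{\bf Proof of Theorem~\ref{thm:general}}]
Let $m\ge2$, and let $P$ be the $m\times m$ matrix with all entries $1/m$. Since $P$ is a projection of rank one, an orthogonal change of coordinates shows that $\{\cN(0,I+H)\}$ is equivalent to observing
\[
Z=(Z_1,\dots,Z_m)\sim\cN(0,I+P\otimes H),\qquad Z_i\in\R^q .
\]

We first approximate this law by an autoregression. Let $L$ be the $m\times m$ matrix with entries $1/m$ strictly below the diagonal and $0$ elsewhere. Then $\|L\|_{\HS}\le1$ and $L+L^\top=P-I/m$. Let $\mathsf P_H$ be the law of $(I-L\otimes H)^{-1}\xi$, with $\xi$ standard normal. The precision matrices of $\cN(0,I+P\otimes H)$ and of $\mathsf P_H$ are
\[
I-P\otimes H+P\otimes H^2(I+H)^{-1}
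\quad\text{and}\quad
I-P\otimes H+m^{-1}I\otimes H+L^\top L\otimes H^2 .
\]
Both have their spectra in $[1/2,2]$. By \eqref{tv}, the two laws are within
\begin{equation}\label{step1}
C\bigl(m^{-1/2}\|H\|_{\HS}+\|H\|\,\|H\|_{\HS}\bigr)
\end{equation}
in total variation. The second term is covered by the claimed bound, since $\|H\|_{\HS}\le\ell_0^{-1/2}\sum_j\sqrt{\ell_j}\|H_j\|_{\HS}$.

Put $c_i=\sqrt{i-1}/m$, $U_1=0$ and $U_i=(i-1)^{-1/2}\sum_{l<i}Z_l$ for $i\ge2$. Under $\mathsf P_H$, the conditional law of $Z_i$ given $Z_1,\dots,Z_{i-1}$ is $\cN(c_iHU_i,I)$. The covariance of $Z$ is within $C\|H\|$ of the identity in operator norm. Hence, for $i\ge2$, $U_i\sim\cN(0,\Gamma_i)$ with $\|\Gamma_i-I\|\le C\|H\|$.

Let $Q_u$ be the isometries of Lemma~\ref{lem:isometry} below. Let $\mathsf P'_H$ be the law under which $Z_i$, given its predecessors, is $\cN(c_iQ_{U_i}H,I)$. The chain rule for relative entropy gives
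\[
{\rm KL}(\mathsf P_H\,\|\,\mathsf P'_H)=\frac12\sum_{i=2}^mc_i^2\;\E_{\mathsf P_H}|HU_i-Q_{U_i}H|^2,
\qquad \sum_{i=1}^mc_i^2=\frac{m-1}{2m}.
\]
By Lemma~\ref{lem:isometry} and Pinsker's inequality, $\|\mathsf P_H-\mathsf P'_H\|_{\rm TV}$ obeys the claimed bound.

It remains to identify $\{\mathsf P'_H\}$. Extend $Q_u$ measurably to an orthogonal map $O_u$ from $\cA_t\oplus\R^{q-\dim\cA_t}$ onto $\R^q$, and put $W_i=O_{U_i}^\top Z_i$. The map $Z\mapsto W$ does not involve $H$, and it can be inverted one coordinate at a time. Under $\mathsf P'_H$ the $W_i$ are independent, with laws $\cN((c_iH,0),I)$. Thus
\[
\{\mathsf P'_H\}\equiv\cS\bigl[\sqrt{(m-1)/(2m)}\;H\bigr].
\]
The set $\Theta$ is bounded, so we conclude by letting $m\to\infty$ in \eqref{step1} and using \eqref{shift}.
\end{proof}

\begin{lemma}\label{lem:isometry}
Under Condition~\ref{cond}, there are linear isometries $Q_u:\cA_t\to\R^q$, measurable in $u\in\R^q$, such that for every $H\in\cA_t$ and $U\sim\cN(0,\Gamma)$,
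\[
\bigl(\E|HU-Q_UH|^2\bigr)^{1/2}\le
\Bigl(\sqrt{2(t+1)}\,\|\Gamma\|+\frac{\|\Gamma-I\|}{\sqrt{\ell_0}}\Bigr)\sum_{j=0}^t\sqrt{\ell_j}\,\|H_j\|_{\HS}.
\]
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:isometry}}]
Define $V:\cA_t\to\R^q$ by $VA=Au$, and let $G=V^\top V$. Let $D$ be the operator on $\cA_t$ that multiplies the $j$th layer by $d_j=\ell_j^{-1/2}$. Take a polar decomposition
\[
VD=Q_uS,\qquad S=(DGD)^{1/2}.
\]
If $S$ is singular, complete $Q_u$ to an isometry by the Gram--Schmidt procedure.

We have $H_ju=d_j^{-1}Q_uSH_j$ and $(S^2-d_j^2)H_j=d_jD(G-I)H_j$. Since $|s-d_j|\le|s^2-d_j^2|/d_j$ for $s\ge0$, it follows that
\begin{equation}\label{polar}
|H_ju-Q_uH_j|=d_j^{-1}\|(S-d_j)H_j\|_{\HS}\le\sqrt{\ell_j}\,\|D(G-I)H_j\|_{\HS}.
\end{equation}

Let $(A_l)$ be an orthonormal basis of $\cA_t$ adapted to the layers. For $u=U$, the $l$th coordinate of $(G-I)H_j$ is $U^\top A_lH_jU-\tr(A_lH_j)$. Its mean is $\tr(A_lH_j(\Gamma-I))$, and its variance is at most $2\|\Gamma\|^2\|A_lH_j\|_{\HS}^2$.

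By Bessel's inequality, the squared means sum to at most $\|\Gamma-I\|^2\|H_j\|_{\HS}^2$. By Condition~\ref{cond}, the sum of $\|A_lH_j\|_{\HS}^2=\tr(H_jA_l^2H_j)$ over the $i$th layer is at most $\ell_i\|H_j\|_{\HS}^2$. The weight $d_i^2$ cancels $\ell_i$, and $d_i^2\le1/\ell_0$. Therefore
\[
\E\|D(G-I)H_j\|_{\HS}^2\le\bigl(2(t+1)\|\Gamma\|^2+\|\Gamma-I\|^2/\ell_0\bigr)\|H_j\|_{\HS}^2 .
\]
Insert this in \eqref{polar} and sum over $j$ with Minkowski's inequality.
\end{proof}

\section{Proofs for Section~\ref{sec:fields}}

\subsection{Preliminaries}

Until the proof of Theorem~\ref{thm:lower}, we assume $\alpha>d/2$, so that $\alpha>1$. We take $N$ large. The positive constants $c,C$ depend only on $d,\alpha,M$. Put
\[
K=\lceil n^{1/(2\alpha+d)}\rceil,\quad R=\lfloor N/10\rfloor,\quad
\varepsilon=K^{-\alpha}\log^2N,\quad \delta=K^{d/2-\alpha}\log^4N .
\]
Then $K=o(N)$, $\delta\to0$, and
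\begin{equation}\label{rates}
\sqrt n\,\varepsilon\le K^{d/2}\log^2N,\qquad
\max\{\varepsilon K^{d/2},\ \sqrt n\,\varepsilon^2,\ \sqrt n\,N^{-\alpha}\}\le\delta .
\end{equation}
For $f_0\in\cF$, let $\cF(f_0)=\{f\in\cF:\|f-f_0\|_\infty\le\varepsilon\}$.

\paragraph{Approximation.}
Fix a smooth even $\chi$ that equals $1$ on $[-1/2,1/2]^d$ and vanishes outside $[-1,1]^d$. Let $\Pi_r$ multiply $\hat h(k)$ by $\chi(k/r)$. We use the following classical facts \cite{Ni}. The operators $\Pi_r$ are uniformly bounded on $L^\infty$ and on $C^\alpha$, and
\[
\|h-\Pi_rh\|_\infty\le Cr^{-\alpha}\|h\|_{C^\alpha}.
\]
For $\phi\in\cP_r$ and $s\ge2$,
\[
\Lip(\phi)\le Cr\|\phi\|_\infty,\qquad
\|\phi\|_\infty\le Cr^{d/s}\|\phi\|_s,\qquad
\sum_k|\hat\phi(k)|\le(2r+1)^{d/2}\|\phi\|_2 .
\]

For $f\in\cF(f_0)$ we always write
\[
g=\Pi_R(f-f_0)\in\cP_R .
\]
Then $\|g\|_\infty\le C\varepsilon$, $\|g\|_{C^\alpha}\le C$ and $\|f-f_0-g\|_\infty\le CN^{-\alpha}$. Decompose $g$ as $\Pi_Kg+\sum_{j\ge0}(\Pi_{2^{j+1}K}-\Pi_{2^jK})g$, and $f_0$ in the same way with $1$ in place of $K$. This gives
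\begin{equation}\label{gbounds}
\Lip(g)\le C\varepsilon K,\qquad \sum_k|\hat g(k)|\le C\varepsilon K^{d/2},\qquad
\Lip(f_0)+\sum_k|\hat f_0(k)|\le C .
\end{equation}

\paragraph{Splitting the sample.}
Let $\sT$ denote either $T$ or $T^\circ$. In both cases $\sT(h)$ is a compression of multiplication by $h$. Hence $\sT(1)=I$, $\sT$ preserves order, and
\begin{equation}\label{comp}
\sT(h)^2\le\sT(h^2),\qquad \|\sT(h)\|\le\|h\|_\infty,\qquad \|\sT(h)\|_{\HS}\le\sqrt n\,\|h\|_\infty .
\end{equation}
Let $\bar v=(N+1,\dots,N+1)-v$, and define the reflection $J$ by $(Jx)_v=x_{\bar v}$. For even $h$, $J$ commutes with $\sT(h)$. The projections of $X\sim\cN(0,\sT(f))$ on the eigenspaces $\mathcal H^\pm=\{x:Jx=\pm x\}$ are therefore independent. If $\cE^\pm$ is the experiment that observes one of them, then
\begin{equation}\label{split}
\{\cN(0,\sT(f))\}\equiv\cE^+\otimes\cE^- .
\end{equation}

Let $N'=\lfloor N/5\rfloor$ and $\Lambda'=\{N'+1,\dots,2N'\}^d$. For $v\in\Lambda'$, the vectors $u_v=(1_v\pm1_{\bar v})/\sqrt2$ are orthonormal in $\mathcal H^\pm$. For $v,w\in\Lambda'$, every coordinate of $v-\bar w$ is at distance more than $R$ from $N\Z$, while every coordinate of $v-w$ is smaller than $N/5$ in absolute value. So, for both choices of $\sT$,
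\begin{equation}\label{subbox}
\langle u_v,\sT(\phi)u_w\rangle=\hat\phi(v-w),\qquad v,w\in\Lambda',\quad \phi\in\cP_R .
\end{equation}

Fix a sign and $f_0\in\cF$. Put $\Sigma=\sT(f_0)$, whose spectrum lies in $[1/M,M]$, and let $H(h)$ be the restriction of $\Sigma^{-1/2}\sT(h)\Sigma^{-1/2}$ to $\mathcal H^\pm$. After multiplication by $\Sigma^{-1/2}$, the observation in $\cE^\pm$ has law $\cN(0,I+H(f-f_0))$. All bounds below are uniform in $f_0$ and in the sign.

\subsection{Proofs of Theorems~\ref{thm:upper}, \ref{thm:lower} and \ref{thm:corrected}}

We need four lemmas. The first adapts Lemma~2 of \cite{BPBFF}.

\begin{lemma}\label{lem:bessel}
For $\phi\in\cP_R$, we have $\|H(\phi)\|_{\HS}\ge c\sqrt n\,\|\phi\|_2$. For $1\le r\le R$, the space $H(\cP_r)$ has leverage at most $Cr^d/n$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:bessel}}]
By \eqref{subbox},
\[
M^2\|H(\phi)\|_{\HS}^2\ge\sum_{v,w\in\Lambda'}\hat\phi(v-w)^2\ge(N'-R)^d\|\phi\|_2^2,
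\]
which is the first claim.

Let $A_l=H(\phi_l)$, with $\phi_l\in\cP_r$, be an orthonormal basis of $H(\cP_r)$. Fix $\lambda$, and put $\sigma=\sum_l\phi_l(\lambda)^2$ and $\phi=\sum_l\phi_l(\lambda)\phi_l$. Then $\phi(\lambda)=\sigma$ and $\|H(\phi)\|_{\HS}=\sqrt\sigma$. Hence
\[
\sigma\le(2r+1)^{d/2}\|\phi\|_2\le C(r^d\sigma/n)^{1/2}.
\]
This gives $\sum_l\phi_l^2\le Cr^d/n$ at every frequency. Since $\Sigma^{-1}\le MI$, \eqref{comp} yields $A_l^2\le MH(\phi_l^2)$. Therefore $\|\sum_lA_l^2\|\le M^2\|\sum_l\phi_l^2\|_\infty\le Cr^d/n$.
\end{proof}

\begin{lemma}\label{lem:local}
On $\cF(f_0)$, we have $\Delta(\cE^\pm,\cS[H(g)/\sqrt2])\le C\delta$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:local}}]
By \eqref{tv} and \eqref{comp}, replacing $f-f_0$ by $g$ costs at most $C\sqrt nN^{-\alpha}\le C\delta$. Let $t\le C\log N$ be the first integer with $2^tK\ge R$. By Lemma~\ref{lem:bessel}, Condition~\ref{cond} holds with
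\[
\cA_j=H(\cP_{\min(2^jK,R)}),\qquad \ell_j=C(2^jK)^d/n .
\]
For $H=H(g)$ we have $\|H\|\le C\varepsilon\le1/4$ and $\|H_0\|_{\HS}\le C\sqrt n\,\varepsilon$. For $1\le j\le t$,
\[
\|H_j\|_{\HS}\le\|H(g-\Pi_{2^{j-1}K}\,g)\|_{\HS}\le C\sqrt n\,(2^jK)^{-\alpha}.
\]
Since $\alpha>d/2$, it follows that $\sum_j\sqrt{\ell_j}\|H_j\|_{\HS}\le C\varepsilon K^{d/2}$. By \eqref{rates}, $\sqrt{t+1}+\|H\|/\sqrt{\ell_0}\le C\log^2N$. Theorem~\ref{thm:general} gives the result.
\end{proof}

The next lemma measures the edge effect. For $\Psi\in\{I,\Phi\}$, define two bilinear forms on $\cP_R$ by
\[
b(h,\phi)=\tfrac12\tr\bigl(H(h)H(\phi)\bigr),\qquad
b_\Psi(h,\phi)=\frac n4\int\Psi\Bigl(\frac h{f_0}\Bigr)\frac\phi{f_0}\,d\lambda .
\]
We consider three pairs $(\sT,\Psi)$, and associate with each a number $\kappa$:
\begin{equation}\label{cases}
\kappa=\begin{cases}
0&\text{for }(T^\circ,I),\\
N^{-1}K^{(d+1)/2}\log^3N&\text{for }(T,\Phi),\\
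N^{-1}K^{(d+2)/2}\log^3N&\text{for }(T,I).
\end{cases}
\end{equation}

\begin{lemma}\label{lem:edge}
For each pair in \eqref{cases}, every $f\in\cF(f_0)$ and every $\phi\in\cP_R$,
\[
|b(g,\phi)-b_\Psi(g,\phi)|\le C(\delta+\kappa)\sqrt n\,\|\phi\|_2 .
\]
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:edge}}]
The projection on $\mathcal H^\pm$ is $(I\pm J)/2$, so
\[
4b(g,\phi)=\tr\bigl((I\pm J)\Sigma^{-1}\sT(g)\Sigma^{-1}\sT(\phi)\bigr).
\]

First let $\sT=T^\circ$. Put $h=g/f_0^2$, so that $\|h\|_{C^\alpha}\le C$ and $4b(g,\phi)=\tr((I\pm J)T^\circ(h\phi))$. Averaging over $\Lambda^*$ integrates $\cP_{2R}$ exactly. Hence
\[
\Bigl|\tr T^\circ(h\phi)-n\int h\phi\Bigr|\le2n\|h-\Pi_Rh\|_\infty\|\phi\|_2\le CnN^{-\alpha}\|\phi\|_2 .
\]
For $\lambda\in\Lambda^*$, $\langle e_\lambda,Je_\lambda\rangle$ vanishes unless $2\lambda=0$. Thus
\[
|\tr(JT^\circ(h\phi))|\le2^d\|h\phi\|_\infty\le C\varepsilon\sqrt n\,\|\phi\|_2 .
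\]
By \eqref{rates}, this settles the first pair.

Now let $\sT=T$. Then
\begin{equation}\label{m01}
4b(g,\phi)=\int\phi\,(m_0\pm m_1)\,d\lambda,\qquad
m_a(\lambda)=\langle J^a\Sigma^{-1}e_\lambda,\,T(g)\Sigma^{-1}e_\lambda\rangle .
\end{equation}
Put $\tau=(\log N)/N$. The operator $\Phi$ is convolution with the Fej\'er kernel, a probability density whose first absolute moment is at most $C\tau$. Moreover $\langle e_\lambda,T(h)e_\lambda\rangle=n\Phi h(\lambda)$.

Fix $\lambda$, write $e=e_\lambda$, and let $\rho_h=(T(h)-h(\lambda))e$. Applying \eqref{comp} to $h-h(\lambda)$, we get
\begin{equation}\label{rho}
|\rho_h|^2\le Cn\tau\|h\|_\infty\Lip(h),\qquad
|\langle\rho_h,e\rangle|=n|\Phi h(\lambda)-h(\lambda)|\le Cn\tau\Lip(h).
\end{equation}
Let $y=\Sigma^{-1}\rho_{f_0}$, so that $\Sigma^{-1}e=(e-y)/f_0(\lambda)$. By \eqref{gbounds} and \eqref{rho},
\[
|y|^2+|\rho_{f_0}|^2\le Cn\tau,\qquad |\rho_g|^2\le Cn\tau\varepsilon^2K .
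\]
Since $J$ commutes with $\Sigma$ and $T(g)$, we have
\begin{align*}
f_0(\lambda)^2m_a(\lambda)&=\langle J^ae,T(g)e\rangle-2\operatorname{Re}\langle J^ay,T(g)e\rangle+\langle J^ay,T(g)y\rangle,\\
\langle J^ay,T(g)e\rangle&=g(\lambda)\langle J^ay,e\rangle+\langle J^ay,\rho_g\rangle,\\
\langle J^ay,e\rangle&=\langle J^a\rho_{f_0},e-y\rangle/f_0(\lambda).
\end{align*}
By the Cauchy--Schwarz inequality, these identities give
\begin{equation}\label{ma}
\bigl|f_0(\lambda)^2m_a(\lambda)-\langle J^ae,T(g)e\rangle\bigr|
\le C\varepsilon|\langle J^a\rho_{f_0},e\rangle|+Cn\tau\varepsilon\sqrt K .
\end{equation}

For $a=0$, \eqref{rho} and \eqref{ma} yield
\[
\|m_0-nf_0^{-2}\Phi g\|_\infty\le Cn\tau\varepsilon\sqrt K .
\]
For $a=1$, note that
\[
\langle Je_\lambda,T(h)e_\lambda\rangle=\sum_{v,w\in\Lambda}\hat h(v-w)e^{i(w-\bar v)\cdot\lambda}.
\]
This trigonometric polynomial has at most $2^dn$ nonzero coefficients. Each is bounded by $\sum_k|\hat h(k)|$, because $w-\bar v$ and $v-w$ together determine $(v,w)$. So its $L^2$ norm is at most $C\sqrt n\sum_k|\hat h(k)|$. Using this for $h=1$, $f_0$ and $g$ in \eqref{ma}, together with \eqref{gbounds}, we obtain
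\[
\|m_1\|_2\le C\sqrt n\,\varepsilon K^{d/2}+Cn\tau\varepsilon\sqrt K .
\]
Finally, the moment bound on the Fej\'er kernel gives
\[
\|f_0^{-1}\Phi g-\Phi(g/f_0)\|_\infty\le C\tau\varepsilon,\qquad
\|\Phi g-g\|_\infty\le C\tau\varepsilon K .
\]
We use the first of these for $\Psi=\Phi$ and the second for $\Psi=I$. Inserting the bounds in \eqref{m01} and applying \eqref{rates} completes the proof.
\end{proof}

Let $\cG^\Psi=\cS[\tfrac12\sqrt n\,\Psi^{1/2}\log f]$. Two independent copies of $\cG^\Psi$ are equivalent to $\cG_N$ if $\Psi=I$, and to $\cG_N^c$ if $\Psi=\Phi$.

\begin{lemma}\label{lem:pilot}
In each of the experiments $\cE^+$ and $\cG^\Psi$, there is an estimator $f^*$, with values in a finite subset of $\cF$, such that $\sup_{f\in\cF}P_f(\|f^*-f\|_\infty>\varepsilon)\to0$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:pilot}}]
In $\cE^+$, replacing $f$ by $\Pi_Rf$ changes the law by at most $C\delta$, by \eqref{tv}. After this replacement, \eqref{subbox} shows that the variables $Y_v=\langle u_v,X\rangle$, $v\in\Lambda'$, are stationary with spectral density $\Pi_Rf$. Let $n_k$ be the number of pairs of $\Lambda'$ at lag $k$, so that $n_k\ge cn$ for $|k|_\infty\le K$. Put
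\[
\tilde h(\lambda)=\sum_{|k|_\infty\le K}\chi(k/K)e^{ik\cdot\lambda}\,n_k^{-1}\sum_{v-w=k}Y_vY_w .
\]
This element of $\cP_K$ has mean $\Pi_Kh$, with $h=f$. Its pointwise variance is at most $C\sum_kn_k^{-1}\le CK^d/n\le CK^{-2\alpha}$.

In $\cG^\Psi$, take $h=\log f$, which also has bounded $C^\alpha$ norm. Since $\omega(k)\ge1/2$ for $|k|_\infty\le K$, rescaling the observed cosine coefficients gives a Gaussian $\tilde h\in\cP_K$ with mean $\Pi_Kh$ and the same variance bound.

A polynomial of degree at most two in Gaussian variables has $L^s$ norm at most $s-1$ times its $L^2$ norm \cite[Theorem~5.10]{Ja}. Taking $s=\log N$, we get in both cases
\[
\E\|\tilde h-h\|_\infty\le CK^{-\alpha}+CK^{d/s}\bigl(\E\|\tilde h-\E\tilde h\|_s^s\bigr)^{1/s}\le CK^{-\alpha}\log N=o(\varepsilon).
\]
The set $\cF$ is totally bounded in the uniform norm. Let $f^*$ be the point of a finite $\varepsilon/4$-net of $\cF$ that is closest to $\tilde h$ in the first case, and to $\exp\tilde h$ in the second.
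\end{proof}

\begin{proof}[{\bf Proof of Theorems~\ref{thm:upper} and \ref{thm:corrected}}]
Fix a pair in \eqref{cases}. By Lemma~\ref{lem:bessel}, $b$ is an inner product on $\cP_R$, and its norm satisfies $\|\phi\|_b\ge c\sqrt n\|\phi\|_2$. Write $b_\Psi(h,\phi)=b(Bh,\phi)$, where $B$ is self-adjoint and nonnegative for $b$. Comparing pairwise distances shows that, on $\cF(f_0)$,
\[
\cS[H(g)/\sqrt2]\equiv\cS[g],\qquad
\cS[\tfrac12\sqrt n\,\Psi^{1/2}(g/f_0)]\equiv\cS[B^{1/2}g],
\]
where the right-hand sides are shifts in $(\cP_R,b)$. Since $|\sqrt x-1|\le|x-1|$ for $x\ge0$, Lemma~\ref{lem:edge} gives
\[
\|(B^{1/2}-I)g\|_b\le\|(B-I)g\|_b=\sup_{\|\phi\|_b\le1}|b_\Psi(g,\phi)-b(g,\phi)|\le C(\delta+\kappa).
\]
Furthermore,
\[
\sqrt n\,\|\log f-\log f_0-g/f_0\|_2\le C\sqrt n\,(\varepsilon^2+N^{-\alpha})\le C\delta .
\]
Combining these bounds with \eqref{shift} and Lemma~\ref{lem:local}, we obtain
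\begin{equation}\label{loc}
\Delta(\cE^\pm,\cG^\Psi)\le C(\delta+\kappa)\quad\text{on }\cF(f_0),\ \text{uniformly in }f_0\in\cF .
\end{equation}

Suppose that $\kappa\to0$. In $\cE^+\otimes\cE^-$, keep the first observation and compute $f^*$ from it. Apply to the second observation a kernel that realizes \eqref{loc} for $f_0=f^*$. The two observations are independent, so the error is at most $C(\delta+\kappa)+P_f(f\notin\cF(f^*))$. The same construction works in the reverse direction. By Lemma~\ref{lem:pilot}, on the whole of $\cF$,
\[
\Delta(\cE^+\otimes\cE^-,\ \cE^+\otimes\cG^\Psi)\to0 .
\]
Repeating the argument with $f^*$ computed from the factor $\cG^\Psi$ gives
\[
\Delta(\cE^+\otimes\cG^\Psi,\ \cG^\Psi\otimes\cG^\Psi)\to0 .
\]
By \eqref{split}, $\{\cN(0,\sT(f))\}$ is asymptotically equivalent to $\cG^\Psi\otimes\cG^\Psi$.

It remains to check when $\kappa\to0$. We have $K\asymp N^{d/(2\alpha+d)}$. For $(T^\circ,I)$ there is nothing to check. For $(T,\Phi)$ the condition is $d(d+1)<2(2\alpha+d)$, that is, $\alpha>d(d-1)/4$. These two cases prove Theorem~\ref{thm:corrected}. For $(T,I)$ the condition is $d(d+2)<2(2\alpha+d)$, that is, $\alpha>d^2/4$. As $d^2/4\ge d/2$, this case, the first case and the triangle inequality prove Theorem~\ref{thm:upper}.
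\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:lower}}]
First let $d=2$, so that $\alpha\le d/2$. For a small constant $c_0>0$, the densities $1$ and $1+c_0n^{-1/2}\cos(N\lambda_1)$ both belong to $\cF$. They give the same law in $\cE_N$, because no pair of sites has lag $N$ in the first coordinate. In $\cG_N$, the distance between their shifts tends to $c_0/2$. In $\cW_N$, they give the laws $\cN(0,I)$ and $\cN(0,(1+c_0n^{-1/2})I)$ on $\R^n$. In both of these experiments the total variation distance stays away from zero, which proves the claim.

Now let $d\ge3$, so that $d(d-1)/4\ge d/2$. Choose $\alpha'\in[\alpha,d^2/4]$ with $\alpha'>d(d-1)/4$, and take $\alpha'<d^2/4$ if $\alpha<d^2/4$. Constants may now depend on $\alpha'$. Put $K=\lceil n^{1/(2\alpha'+d)}\rceil$ and $p=K^d$.

Fix a nonzero smooth function $\psi_0$ with compact support in $(0,1)^d$, and let $\psi=\partial_1\psi_0$. For $z\in\{0,\dots,K-1\}^d$ and $\lambda\in(-\pi,\pi]^d$, define
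\[
\psi_z(\lambda)=\psi(K\lambda-z)+\psi(-K\lambda-z),\qquad
h_\theta=c_0\sqrt{p/n}\,\sum_z\theta_z\psi_z,\quad \theta\in\R^p .
\]
The functions $\psi_z$ are even and have disjoint supports, and $\sqrt{p/n}\asymp K^{-\alpha'}$. Hence, for small $c_0$, the densities $f_\theta=\exp h_\theta$ with $\theta\in\{-1,1\}^p$ belong to $\cF(\alpha,M)\cap\cF(\alpha',M)$. We restrict all experiments to these densities. By Theorem~\ref{thm:corrected} at smoothness $\alpha'$, we have $\Delta(\cE_N,\cG_N^c)\to0$ and $\Delta(\cW_N,\cG_N)\to0$. It therefore suffices to bound $\Delta(\cG_N,\cG_N^c)$ from below.

For all $\theta\in\R^p$ we have $\sqrt{n/2}\,\|h_\theta\|_2=s|\theta|$, where $s>0$ does not depend on $N$. Thus $\cG_N\equiv\cS[s\theta]$.

Replacing $\psi_z$ by $\psi_0(K\lambda-z)-\psi_0(-K\lambda-z)$ in $h_\theta$ gives a function $w_\theta$ with $h_\theta=K^{-1}\partial_1w_\theta$ and $\|w_\theta\|_2\le C\|h_\theta\|_2$. So, for a small constant $c_1$,
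\[
\sum_{|k_1|\le c_1K}|\hat h_\theta(k)|^2\le c_1^2\|w_\theta\|_2^2\le\tfrac12\|h_\theta\|_2^2 .
\]
Since $\omega(k)\le1-c_1K/N$ when $|k_1|>c_1K$, it follows that
\[
\|\Phi^{1/2}h_\theta\|_2^2\le(1-\eta)\|h_\theta\|_2^2,\qquad \eta=\frac{c_1K}{2N},\quad\theta\in\R^p .
\]
Consequently $\cG_N^c$ is a randomization of $\cS[s'\theta]$, where $s'=s\sqrt{1-\eta}$.

Let $\pi_0$ and $\pi_1$ be the probabilities that a standard normal variable exceeds $s$ and $s'$, respectively. Then $\pi_1-\pi_0\asymp\eta$. Consider estimating $\theta$ under the uniform prior on $\{-1,1\}^p$. The loss is $1$ if more than $x=p(\pi_0+\pi_1)/2$ coordinates are wrong, and $0$ otherwise.

In $\cS[s\theta]$ and in $\cS[s'\theta]$, the coordinates of $\theta$ are independent under the posterior. Taking the sign of each observation minimizes each posterior error probability, so it makes the number of errors stochastically smallest. This rule is therefore Bayes, and its number of errors is binomial. Randomization cannot lower the Bayes risk, so
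\[
\Delta(\cG_N,\cG_N^c)\ge P\{{\rm Bin}(p,\pi_1)>x\}-P\{{\rm Bin}(p,\pi_0)>x\}.
\]
Finally,
\[
\sqrt p\,(\pi_1-\pi_0)\asymp K^{(d+2)/2}/N\asymp N^{(d^2-4\alpha')/(4\alpha'+2d)} .
\]
By the central limit theorem, the difference of the two probabilities stays away from zero if $\alpha'=d^2/4$, and tends to one if $\alpha'<d^2/4$.
\end{proof}

\end{document}
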